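\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Le}{\Lambda_\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Strong solutions of critical fractional stochastic Burgers]{Strong solutions of the critical\\ fractional stochastic Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article establishes strong existence and pathwise uniqueness for the fractional stochastic Burgers equation on the circle at the critical exponent $\gamma=3/2$, for every sufficiently small fixed coupling constant. The equation describes the fluctuations of asymmetric exclusion with long jumps. At this exponent regularity structures and paracontrolled calculus do not apply, and only uniqueness in law was known. We show that every stationary energy solution is a function of its initial value and its noise, and that regularized solutions of the associated fractional KPZ equation converge in probability from every continuous initial height. The proof uses no expansion of the solution. It rests on convexity and on a multiscale bound for the polymer that represents the Malliavin derivative.
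\end{abstract}
\maketitle

\section{Introduction}

\subsection{The macroscopic level}
Singular stochastic partial differential equations (SPDEs) are well understood when they are subcritical, that is, when the nonlinearity becomes negligible at small scales. Regularity structures \cite{Hai} and paracontrolled distributions \cite{GIP} then give the solution as a function of the noise, by means of a finite expansion. A basic example is the stochastic Burgers equation, the derivative of the KPZ equation. It is the case $\gamma=2$ of the family
\begin{equation}\label{family}
du=-(-\Delta)^{\gamma/2}u\,dt+\lambda\,\partial_x(u^2)\,dt+\sqrt{2(-\Delta)^{\gamma/2}}\,dW,
\end{equation}
all of whose members leave white noise invariant. Zooming in to the length scale $r$ multiplies $\lambda$ by $r^{\gamma-3/2}$. Hence $\gamma=3/2$ is critical: the nonlinearity has the same strength at every scale, and no finite expansion gains regularity.

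Energy solutions, introduced by Gon\c calves and Jara \cite{GJ14}, still give a meaning to \eqref{family}. Gubinelli and Jara \cite{GuJ} constructed them on the circle and proved pathwise uniqueness for $\gamma>5/2$. Gubinelli and Perkowski \cite{GP20} proved uniqueness in law for $\gamma>3/2$. Work of Gr\"afner, Perkowski and Popat \cite{GrP,GPP} extended this to $\gamma=3/2$. These critical results concern laws, and they leave open whether the noise determines the solution. That the pathwise theories stop exactly at this exponent is pointed out in \cite{GJ18} and again in \cite{CCGO}.

The answer is not obvious. Two other critical or scale-invariant objects of the subject, the two-dimensional stochastic heat flow and the directed landscape, are black noises \cite{GT,HP}, so they are not generated by a white noise. For finite-dimensional equations with critical drift, Luo and Zhao \cite{LZ} recently proved strong solvability under a smallness condition and showed that it fails in general. Results on critical SPDEs such as \cite{DG,GR} require a coupling that vanishes with the cutoff.

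In this article we prove that \eqref{family} with $\gamma=3/2$ has a unique strong solution on the circle when $|\lambda|$ is below a positive constant. The coupling is fixed and the solution is not Gaussian. To our knowledge this is the first strong well-posedness theorem for a scaling-critical singular SPDE at a fixed coupling.

\subsection{The microscopic level}
Equation \eqref{family} arises from particle systems with jump rates of order $|x|^{-1-\gamma}$. It was derived on the line by Gon\c calves and Jara \cite{GJ18} and by Sethuraman \cite{Set}, for several species in \cite{CCGO}, and on an interval, with the regional fractional Laplacian, by Cardoso and Gon\c calves \cite{CG}. The last paper is our starting point. The exponent $3/2$ is the one at which the equation appears without weakening the asymmetry.

In these derivations $W$ is the limit of the Dynkin martingales, which retain very little of the randomness in the jump clocks. Our question is whether the remaining microscopic randomness survives in the limit. We study it on a regularized equation, in the spirit of Funaki and Quastel \cite{FQ}. The regularization is designed to have three properties at once: white noise is invariant, heights are ordered by the dynamics, and the height is a convex function of its initial value.

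\subsection{Strategy of the proof and final comments}
The derivative of the height with respect to its past is the law $p$ of a Markov process, which we call the polymer. The noise at scale $r$ influences the height through $r^{-1/2}\sum_Jp(J)^2$, where $J$ runs over intervals of length $r$. Small scales are therefore forgotten if $p(J)\lesssim r^a$ for some $a>1/2$, uniformly in the cutoff. We prove this in three steps.

First, by convexity, the difference between a perturbed solution and the original one is a supersolution of the linearized equation. This gives barriers for the polymer, although its drift is a distribution of critical regularity. Second, one Cameron--Martin perturbation of the initial height provides barriers at many scales simultaneously. Third, a barrier works at every scale where the nonlinear part of the two solutions is small. Some scales always fail, but the probability that a fixed fraction of $m$ scales fails is exponentially small in $m$, with a rate that is large for small $\lambda$.

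Several tools are borrowed. The control interpretation of the KPZ equation is developed in \cite{GP17}. The forward--backward martingale decomposition is due to Lyons and Zheng \cite{LyZ} and is the ``It\^o trick'' of \cite{GuJ}. Compactness from bounds on Malliavin derivatives goes back to \cite{DMN} and was used to construct strong solutions of SDEs in \cite{MP}. The iteration over scales is in the tradition of \cite{AL}. The passage from strong existence and uniqueness in law to pathwise uniqueness is the argument of \cite{Che}. The one deep result that we quote is uniqueness in law \cite{GPP}.

We treat only the circle, and not the line or the regional operator of \cite{CG}. We also prove nothing for large $\lambda$. In view of the conjecture of \cite{GJ18} that the limit $\lambda\to\infty$ is the KPZ fixed point, we expect that strong solutions then cease to exist.

\medskip
\textbf{Outline of the article:}
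Section \ref{secstat} contains the definitions and the main results, Theorems \ref{thm1} and \ref{thm2}. In Section \ref{seccomp} we deduce compactness in probability from two estimates, Propositions \ref{propY} and \ref{propp}, which are proved in Section \ref{secproof}. The limit points are identified in Section \ref{secchar}. Appendices \ref{appA} and \ref{appB} collect elementary facts that do not involve the nonlinear dynamics.

\section{Statement of results}\label{secstat}

\subsection{Stochastic partial differential equations}

\subsubsection{Operators and notation}
Let $\T=\mathbb R/\mathbb Z$ and $\Lambda=(-\Delta)^{3/4}$. Let $L^2_0$ be the mean-zero subspace of $L^2(\T)$, let $\mu$ be the law of white noise on $L^2_0$, and let $W$ be a cylindrical Wiener process on $L^2_0$. We consider
\begin{equation}\label{sbe}
du=-\Lambda u\,dt+\lambda\,\partial_x(u^2)\,dt+\sqrt{2\Lambda}\,dW
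\end{equation}
for $t\in[0,1]$. Longer time intervals are covered by restarting.

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of $L^2(\T)$, and $\la a\ra=1+|a|$ for a number $a$. For $x\in\T$, $|x|$ is the distance to $0$. For $z=(x,t)$ put
\[
|z|=\max(|x|,|t|^{2/3}),\qquad Q(R)=\{z\in\T\times[0,1]:|z|\le R\}.
\]
Fix an even nonnegative $\rho\in C_c^\infty((-\frac12,\frac12))$ of integral one, and let $\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$.

A \emph{scale} is a number $2^{-n}$ with $n\ge0$. Fix a smooth even $\theta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Let $P_r$ be the Fourier multiplier $\theta(rk)$, $k\in\mathbb Z$, and let
\[
\Delta_r=P_r-P_{2r},\qquad \widetilde\Delta_r=P_{r/4}-P_{8r}.
\]
The symbol of $\Delta_r$ is supported in $\frac1{2r}\le|k|\le\frac2r$. The operator $\widetilde\Delta_r$ is a sum of five neighbouring blocks, and its symbol equals $1$ for $\frac1{4r}\le|k|\le\frac4r$.

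\subsubsection{Martingale problem}
For $\varphi\in C^\infty(\T)$ let $\mathcal A^\delta_{s,t}(\varphi)=-\int_s^t\la(\rho_\delta*u_\tau)^2,\varphi'\ra\,d\tau$.

\begin{definition}\label{defes}
A continuous distribution-valued process $u$ is a stationary energy solution of \eqref{sbe} if the following conditions hold.
\begin{enumerate}
\item $u_t$ has law $\mu$ for every $t$.
\item $\E|\mathcal A^\delta_{s,t}(\varphi)-\mathcal A^{\delta'}_{s,t}(\varphi)|^2\le C\delta^{1/2}(t-s)\|\varphi'\|^2$ for $0<\delta'\le\delta\le1$. We denote the limit as $\delta\to0$ by $\mathcal A_{s,t}(\varphi)$.
\item There is a cylindrical Wiener process $W$, for a filtration to which $u$ is adapted, such that for all $\varphi$
\begin{equation}\label{weak}
u_t(\varphi)=u_0(\varphi)-\int_0^tu_s(\Lambda\varphi)\,ds+\lambda\mathcal A_{0,t}(\varphi)+W_t(\sqrt{2\Lambda}\,\varphi).
\end{equation}
\item The process $(u_{1-t})$ satisfies (3) with $-\lambda$ in place of $\lambda$ and another Wiener process.
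\end{enumerate}
\end{definition}

By \eqref{weak}, $W$ is a function of $u$. We call it \emph{the noise of $u$}.

\begin{prop}[Gr\"afner, Perkowski and Popat]\label{propgpp}
For each $\lambda$, any two stationary energy solutions of \eqref{sbe} have the same law.
\end{prop}

This is \cite[Theorem 3.7]{GPP}, combined with the criterion 2.19 of that paper. It is applied with $H=L^2_0$, $V=H^{3/4}(\T)\cap L^2_0$, $A=\Lambda$ and $B(f,g)=\lambda\partial_x(fg)$. The required bound on $B$ is the trace inequality from $H^{3/4}(\T^2)$ to $H^{1/4}$ of the diagonal.

\subsection{The regularized models}
For small $\e>0$ put $\nu=\log(1/\e)$ and $r_*=\e\nu^2$. Define
\[
\Le=\Lambda+\mathcal J,\qquad \mathcal Jf(x)=\nu\e^{-5/2}\int_{-\e}^{\e}[f(x)-f(x+y)]\,dy .
\]
The symbol of $\mathcal J$ lies between $0$ and $C\nu\min(\e^{1/2}k^2,\e^{-3/2})$. Hence the symbol $\ell$ of $\Le$ satisfies
\begin{equation}\label{symbol}
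|k|^{3/2}\le\ell(k)\le C|k|^{1.51}\quad\text{for all }k,\qquad \ell(k)\le C|k|^{3/2}\quad\text{for }|k|\le 2/r_* .
\end{equation}
Let $\Phi$ be smooth, even and convex, with $\Phi(a)=a^2$ for $|a|\le\nu\e^{-1/2}$, $|\Phi'|\le3\nu\e^{-1/2}$ and $\Phi''\le2$. Let $c_\e=\int(\rho_\e*u)(0)^2\,\mu(du)$. For $f\in C(\T)$, let $h=h^\e[f]$ be the solution of
\begin{equation}\label{model}
dh=-\Le h\,dt+\lambda\big[\rho_\e*\Phi(v)-c_\e\big]dt+\partial_x^{-1}\sqrt{2\Le}\,dW,\qquad v=\rho_\e*\partial_xh,\qquad h_0=f .
\end{equation}
The nonlinearity is globally Lipschitz and smoothing, so there is a unique continuous mild solution. The \emph{stationary solution} is the one with $f=\partial_x^{-1}u_0$, where $u_0\sim\mu$ is independent of $W$. For this solution $u^\e=\partial_xh^\e$ is a stationary process with marginal $\mu$; see Section \ref{secfb}.

\subsection{Main results}

\begin{thm}\label{thm1}
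There is $\lambda_0>0$ such that the following holds for $|\lambda|\le\lambda_0$. For every $f\in C(\T)$, as $\e\to0$, $h^\e[f]$ converges in probability in $C(\T\times[0,1])$ to a process $h[f]$ adapted to the filtration of $W$. There is a version of the limits such that, almost surely, for all $f,g\in C(\T)$,
\[
\|h[f]-h[g]\|_\infty\le\|f-g\|_\infty,\qquad f\le g\ \Longrightarrow\ h[f]\le h[g].
\]
\end{thm}

\begin{thm}\label{thm2}
Let $|\lambda|\le\lambda_0$.
\begin{itemize}
\item \emph{Strong existence.} If $u_0\sim\mu$ is independent of $W$, then
\begin{equation}\label{formula}
u=\partial_xh[\partial_x^{-1}u_0]
\end{equation}
is a stationary energy solution of \eqref{sbe} with noise $W$.
\item \emph{Pathwise uniqueness.} Every stationary energy solution, on any probability space, is given by \eqref{formula} in terms of its initial value and its noise.
\end{itemize}
Moreover, $h[\partial_x^{-1}u_0](x,t)$ belongs to the Malliavin--Sobolev space $\mathbb D^{1,2}$ of $(u_0,W)$. If $\lambda\neq0$, the process $u$ is not Gaussian.
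\end{thm}

Changing the signs of $h$ and $W$ changes the sign of $\lambda$. We therefore assume from now on that $0\le\lambda\le1$ and $3\lambda\|\rho'\|_\infty\le1$. The constants $c$, $C$ and those implicit in $\lesssim$ do not depend on $\lambda$, on the scales or on $\e$, which is always taken small enough.

\section{Compactness of the sequence of height functions}\label{seccomp}

\subsection{The polymer}
The linearization of \eqref{model} around a solution $h$ is $\partial_t\phi=\mathcal L_t\phi$, where
\[
\mathcal L_t\phi=-\Le\phi+\lambda\rho_\e*\big(\Phi'(v_t)\,\rho_\e*\phi'\big).
\]
The last term vanishes on constants. Its kernel is supported in $|x-y|\le\e$ and bounded by $3\lambda\|\rho'\|_\infty\nu\e^{-5/2}$, so it is dominated by the kernel of $\mathcal J$. Consequently
\begin{equation}\label{gen}
\mathcal L_t\phi(x)=-\Lambda\phi(x)+\int j_t(x,y)[\phi(y)-\phi(x)]\,dy,\qquad 0\le j_t(x,y)\le2\nu\e^{-5/2}\mathbf 1_{|x-y|\le\e}.
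\end{equation}
For each realization of $h$, this generates a Markov process $X$ running backwards in time: a $3/2$-stable process with additional short jumps at a bounded rate. We write $\mathbf P_z$ and $\mathbf E_z$ for its law and expectation when it starts from $z=(x,t)$. We write $p^s_{x,t}$ for the law of $X_s$, $s\le t$.

Let $\tilde h$ be a second solution with the same noise, and let $d=\tilde h-h$. Then $d$ solves the linearized equation with $\Phi'(v)$ replaced by an average of $\Phi'$. That operator also has the form \eqref{gen}, so
\begin{equation}\label{maxp}
\min d_0\le d\le\max d_0 .
\end{equation}
If $d_0=\Psi$ is smooth, then $d$ is smooth in $x$ and $C^1$ in $t$, and the convexity of $\Phi$ gives $\partial_td\ge\mathcal L_td$. Hence, for every stopping time $\tau$ of the backward process,
\begin{equation}\label{super}
d(z)\ge\mathbf E_z\,d(X_\tau,\tau).
\end{equation}

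From now on $h$ is the stationary solution. Write $h=Z+\lambda Y$, where $Z$ is the solution for $\lambda=0$ and
\[
Y_t=\int_0^te^{-(t-s)\Le}\big[\rho_\e*\Phi(v_s)-c_\e\big]ds .
\]
A superscript $\Psi$ means that $u_0$ is replaced by $u_0+\Psi'$. For $\tilde h_0=h_0+\Psi$ we have
\begin{equation}\label{diff}
d_t=e^{-t\Le}\Psi+\lambda(Y^\Psi_t-Y_t).
\end{equation}
By the Cameron--Martin formula and the Cauchy--Schwarz inequality, every event $A$ determined by $(u_0,W)$ satisfies
\begin{equation}\label{CM}
\PP(A^\Psi)\le e^{\|\Psi'\|^2/2}\,\PP(A)^{1/2}.
\end{equation}

The next two results are proved in Section \ref{secproof}.

\begin{prop}\label{propY}
The event $\Omega_\e=\{\|v\|_\infty\le\nu\e^{-1/2}\}$ satisfies $\PP(\Omega_\e^c)\le C_q\e^q$ for every $q$. There are random variables $\G(R)\ge1$, functions of $(u_0,W)$ indexed by the scales $R\ge\e^{9/10}$, with the following properties.
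\begin{enumerate}
\item For every set $\mathcal R$ of $m$ such scales, every $M\ge2$ and every $n>0$,
\[
\PP\big(\#\{R\in\mathcal R:\G(R)>M\}\ge n\big)\le e^{Cm-cMn}.
\]
\item On $\Omega_\e$, $\ \sup_{Q(R)}|Y|\lesssim\sqrt R\,\G(R)^2$.
\item On $\Omega_\e$, $\ \sup_{t\le R^{3/2}}\|Y_t\|_\infty+\sup_{t\le1}\|(1-P_R)Y_t\|_\infty\lesssim R^{1/4}\G(1)^2$.
\end{enumerate}
\end{prop}

\begin{prop}\label{propp}
There is $\lambda_0>0$ such that for $\lambda\le\lambda_0$, $t\in(0,1]$ and $r\in[\e^{9/10},1]$,
\[
\E\sup_{x,y}p^0_{x,t}([y-r,y+r])\lesssim r^{3/5}t^{-1/2}.
\]
\end{prop}

In the rest of this section $\lambda\le\lambda_0$.

\subsection{Bounds on the Malliavin derivative}
Fix $(x,t)$. Let $F_\e=h^\e(x,t)$, $e_k(y)=e^{2\pi iky}$ and $\hat p^s(k)=p^s_{x,t}(e_k)$. For fixed $\e$, $F_\e$ is Lipschitz and differentiable along Cameron--Martin directions, and its derivative solves the linearized equation. Thus, for $k\ne0$, the $k$-th Fourier coefficients of its derivatives with respect to $u_0$ and to $dW_s$, $s<t$, have moduli
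\begin{equation}\label{deriv}
\frac{|\hat p^0(k)|}{2\pi|k|}\qquad\text{and}\qquad\frac{\sqrt{2\ell(k)}}{2\pi|k|}\,|\hat p^s(k)| .
\end{equation}

\begin{lem}\label{lemspace}
We have $\E\int_0^t\sum_{k\ne0}|k|^{-0.48}|\hat p^s(k)|^2\,ds\lesssim1$.
\end{lem}

\begin{proof}
Integrating the Fej\'er kernel against $p\otimes p$ shows that any probability measure $p$ satisfies
\[
\sum_{|k|\le1/r}|\hat p(k)|^2\lesssim r^{-1}\sup_yp([y-r,y+r]).
\]
Let $r\ge\e^{1.01}$. By stationarity and Proposition \ref{propp}, the expectation of the supremum for $p=p^s_{x,t}$ is at most a constant times
\[
\max(r,\e^{9/10})^{3/5}(t-s)^{-1/2}\le r^{0.53}(t-s)^{-1/2}.
\]
So the frequencies $\frac1{2r}<|k|\le\frac1r$ contribute $O(r^{0.01})$, which is summable over scales.

The remaining frequencies satisfy $|k|\ge\e^{-1.01}/2$. For these we use
\[
\mathcal L_se_k=-\ell(k)e_k+O\big(\nu\e^{-1/2}|k|\,|\hat\rho(\e k)|\big).
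\]
Dynkin's formula gives $|\hat p^s(k)|\le e^{-(t-s)\ell(k)}+C\nu\e^{-1/2}|\hat\rho(\e k)|$. The first term contributes at most $C\sum|k|^{-1.98}$. The second is negligible, since $\hat\rho$ decays faster than any power.
\end{proof}

\begin{lem}\label{lemtime}
For each $k$, $\ \lim_{\tau\to0}\limsup_{\e\to0}\sup_{|s-s'|\le\tau}\E|\hat p^s(k)-\hat p^{s'}(k)|^2=0$.
\end{lem}

\begin{proof}
Let $\psi$ be real and smooth and let $s'<s$. By the Markov property,
\[
|p^s_{x,t}(\psi)-p^{s'}_{x,t}(\psi)|\le\sup_y|p^{s'}_{y,s}(\psi)-\psi(y)| .
\]
To bound the right side we may assume $s'=0$ and $s\le\tau$, by stationarity. Applying \eqref{super} and \eqref{diff} with $\Psi=\pm\psi$ gives
\[
\sup_y|p^0_{y,s}(\psi)-\psi(y)|\le C_\psi\tau+\|Y_s\|_\infty+\|Y^\psi_s\|_\infty+\|Y^{-\psi}_s\|_\infty .
\]
By Proposition \ref{propY}(1), $\G(1)$ has exponential tails. Hence Proposition \ref{propY}(3) and \eqref{CM} show that the right side is small in probability. The left side is bounded, and the claim follows.
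\end{proof}

\subsection{Conclusion}

\begin{prop}\label{propcomp}
Every sequence $\e_j\to0$ has a subsequence along which the stationary solutions $h^{\e_j}$ converge in probability in $C(\T\times[0,1])$. The values of the limit belong to $\mathbb D^{1,2}$.
\end{prop}

\begin{proof}
By \eqref{symbol}, $\ell(k)k^{-2}\lesssim|k|^{-0.49}$. Therefore \eqref{deriv} and Lemma \ref{lemspace} show that $\E\|DF_\e\|^2\lesssim1$, and that the modes $|k|>n$ contribute $O(n^{-0.01})$ to this quantity. Also $\E F_\e=\lambda t(\E\Phi(v)-c_\e)\to0$.

Let $\mathcal F$ be generated by the modes $|k|\le n$ of $u_0$ and by the increments of the same modes of $W$ over a grid of mesh $t/n'$. Let $\Pi$ be the corresponding projection of the Cameron--Martin space. The Gaussian Poincar\'e inequality, conditionally on $\mathcal F$, gives
\[
\E\big|F_\e-\E[F_\e|\mathcal F]\big|^2\le\E\|(1-\Pi)DF_\e\|^2 .
\]
By Lemma \ref{lemtime}, the upper limit of the right side as $\e\to0$ is arbitrarily small if we take first $n$ and then $n'$ large. The variables $\E[F_\e|\mathcal F]$ are bounded in a finite-dimensional Gaussian Sobolev space, which embeds compactly in $L^2$. Hence $(F_{\e_j})$ is relatively compact in $L^2(\PP)$, and its limit points lie in $\mathbb D^{1,2}$.

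By a diagonal argument, it remains to prove that $(h^{\e_j})$ is tight. The Gaussian fields $Z$ are tight by Kolmogorov's criterion. For $Y$, Proposition \ref{propY}(3) reduces the problem to each Fourier mode. On $\Omega_\e$ such a mode solves a linear differential equation with bounded coefficients, driven by $\int_0^t\la v_\tau^2-c_\e,e_k\ra\,d\tau$. This process is tight by \eqref{holder} below.
\end{proof}

\section{Proof of Propositions \ref{propY} and \ref{propp}}\label{secproof}

\subsection{Forward and backward martingales}\label{secfb}
Let $\Pi_n$ be the projection onto the modes $0<|k|\le n$, and consider the Galerkin system
\[
du=-\Le u\,dt+\lambda\Pi_n\partial_x\rho_\e*\Phi(\rho_\e*u)\,dt+\sqrt{2\Le}\,\Pi_n\,dW,\qquad u(0)=\Pi_nu_0 .
\]
The nonlinear drift is orthogonal to $u$, because $\int v'\Phi(v)=0$. It is divergence free, because its Jacobian is the product of an antisymmetric and a symmetric matrix. So the system is stationary, and $\hat u_t=u_{1-t}$ solves it with $-\lambda$ in place of $\lambda$ and another Wiener process $\hat W$.

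For fixed $\e$, Gronwall's lemma shows that $\rho_\e*u$ converges uniformly to $v$, in probability, as $n\to\infty$. Stationarity and the description of the time reversal thus pass to $u^\e$. By Fatou's lemma, it suffices to prove Lemmas \ref{lemito}--\ref{lempeierls} for the Galerkin system, with constants independent of $n$. We do so, omitting $\Pi_n$ from the notation.

Let $A$ be a matrix, not necessarily symmetric. Then
\begin{equation}\label{LZ}
\int_s^t\big[\la u,Au\ra-\operatorname{tr}A\big]d\tau=\int_s^t\la(2\Le)^{-1/2}Au,dW\ra+\int_{1-t}^{1-s}\la(2\Le)^{-1/2}A\hat u,d\hat W\ra .
\end{equation}
Indeed, the Stratonovich integral $\int\la\Le^{-1}Au,\circ\,du\ra$ changes sign under time reversal. When its forward and backward It\^o expansions are added, the nonlinear drifts cancel and \eqref{LZ} remains. The identity extends to deterministic matrices that are piecewise constant in time.

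The next lemma is the usual estimate of \cite{GuJ}. Colons denote subtraction of the mean.

\begin{lem}\label{lemito}
For $0<\delta'\le\delta\le1$ and $\psi\in L^2(\T)$,
\begin{align}
\E\Big|\int_s^t\la\,{:}(\rho_\delta*u^\e)^2{:}-{:}(\rho_{\delta'}*u^\e)^2{:}\,,\psi\ra\,d\tau\Big|^2&\lesssim\delta^{1/2}(t-s)\|\psi\|^2,\label{ito}\\
\E\Big|\int_s^t\la v^2-c_\e,\psi\ra\,d\tau\Big|^2&\lesssim(t-s)^{4/3}\|\psi\|^2.\label{holder}
\end{align}
\end{lem}

\begin{proof}
The quadratic form in \eqref{ito} can be represented by a matrix $A(k,k')$ supported in $|k|\ge|k'|$, with $|A(k,k')|\lesssim|\hat\psi(k-k')|\min(1,\delta|k|)$. Then
\[
\E\|\Le^{-1/2}Au\|^2\lesssim\|\psi\|^2\sum_{k\ne0}|k|^{-3/2}\min(1,\delta|k|)^2\lesssim\delta^{1/2}\|\psi\|^2,
\]
and \eqref{LZ} gives \eqref{ito}. For \eqref{holder} take $\delta'=\e$ and $\delta=\max(\e,(t-s)^{2/3})$, and use the static bound $\E\la{:}(\rho_\delta*u)^2{:},\psi\ra^2\lesssim\delta^{-1}\|\psi\|^2$.
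\end{proof}

\begin{lem}\label{lemexp}
For each scale $r$ let $a_r:\T\times[0,1]\to[0,1]$ be deterministic. Assume that these functions are piecewise constant in time, for a common finite partition. Then
\[
\E\exp\Big(c\sum_rr^{-3/2}\iint a_r|\Delta_rv|^2\Big)\le\exp\Big(C\sum_rr^{-5/2}\iint a_r\Big).
\]
\end{lem}

\begin{proof}
Let $U$ be twice the exponent on the left. Then $U=\int_0^1\la u,A_tu\ra\,dt$ with $0\le A_t\le2c\sum_rr^{-3/2}\Delta_r^2$. For small $c$ we have $A_t\le\frac14\Le$, and hence $A_t\Le^{-1}A_t\le\frac14A_t$. By \eqref{LZ}, $U=\E U+\mathcal M+\hat{\mathcal M}$, where $\mathcal M$ and $\hat{\mathcal M}$ are terminal values of martingales with brackets at most $U/8$. Thus $\E e^{2\mathcal M-U/2}\le1$, and likewise for $\hat{\mathcal M}$. Writing
\[
U/2=\E U+(\mathcal M-U/4)+(\hat{\mathcal M}-U/4)
\]
and using the Cauchy--Schwarz inequality, we get $\E e^{U/2}\le e^{\E U}$. Finally, $\E|\Delta_rv(x)|^2\lesssim r^{-1}$.
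\end{proof}

\subsection{Joint estimates on boxes}
For each scale $r\ge r_*$, divide $\T$ into intervals $J$ of length $r$. Divide $[0,1]$ into equal intervals $I$ with length in $[r^{3/2}/2,r^{3/2}]$. A \emph{box} is a triple $B=(r,J,I)$. Put
\[
N_t=\rho_\e*\sqrt{2\Le}\,W_t,\qquad H_r={:}v^2{:}-{:}(P_{r/16}v)^2{:}\,,
\]
and
\begin{multline*}
G_B=r^{-3/2}\int_I\!\int_J|\Delta_rv|^2\,dx\,dt+r^{-1/2}\int_J\sup_{s,t\in I}|\Delta_r(N_t-N_s)|\,dx\\
+r^{-3/2}\int_J\sup_{s,t\in I}\Big|\int_s^tP_{r/2}H_r\,d\tau\Big|\,dx .
\end{multline*}
The following lemma takes the place of independence between boxes.

\begin{lem}\label{lempeierls}
For every set $\mathcal B$ of boxes, $\ \E\exp\big(c\sum_{B\in\mathcal B}G_B\big)\le e^{C|\mathcal B|}$.
\end{lem}

\begin{proof}
Let $a_r$ be the indicator of the union of the boxes of $\mathcal B$ at scale $r$. Let $\omega_r(x,t)$ be the sum of $\la\operatorname{dist}(x,J)/r\ra^{-2}$ over those of these boxes for which $t\in I$. Then
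\[
a_r\le\omega_r\lesssim1,\qquad\sum_rr^{-5/2}\iint\omega_r\lesssim|\mathcal B| .
\]
By H\"older's inequality we may treat the three terms of $G_B$ separately. The first is covered by Lemma \ref{lemexp}.

\emph{The second term.} For $x\in J$, the martingale $\sqrt r\,\Delta_rN_t(x)$ has a bracket of order one on $I$, by \eqref{symbol}. Apply Lemma \ref{lemrange} to it, average over $x\in J$, and sum over $\mathcal B$. The sum of the second terms is then at most
\[
C|\mathcal B|+\int_0^1\sum_rr^{-1/2}\la\vartheta_r,\Delta_r\,dN\ra,
\]
where $\vartheta_r$ is predictable and $|\vartheta_r|\le a_r$. The blocks $\Delta_r$ are almost orthogonal, so this stochastic integral has bracket at most $C\sum_rr^{-5/2}\iint a_r\lesssim|\mathcal B|$. The exponential bound follows.

\emph{The third term.} For a function $g$ put
\[
\mathcal T_r[g]=(2\Le)^{-1/2}\rho_\e*(1-P_{r/16})\big[g\,(1+P_{r/16})v\big].
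\]
Since $v^2-(P_{r/16}v)^2$ is the product of $(1-P_{r/16})v$ and $(1+P_{r/16})v$, identity \eqref{LZ} writes $\int\la g,H_r\ra\,d\tau$ as a forward plus a backward stochastic integral of $\mathcal T_r[g]$. We use this with $g=g_x$, the kernel of $r^{-1/2}P_{r/2}$ centred at $x$. Apply Lemma \ref{lemrange} to both martingales, average over $x\in J$, and sum over $\mathcal B$. The sum of the third terms is at most
\begin{equation}\label{third}
4|\mathcal B|+\mathcal M+\hat{\mathcal M}+2\sum_{(r,J,I)\in\mathcal B}\frac1r\int_J\!\int_I\|\mathcal T_r[g_x]\|^2\,dt\,dx .
\end{equation}
Here $\mathcal M$ is the forward stochastic integral of $\sum_r\mathcal T_r[g_r]$, where $g_r=r^{-3/2}P_{r/2}\vartheta_r$ with $\vartheta_r$ predictable and $|\vartheta_r|\le a_r$. The term $\hat{\mathcal M}$ has the same form for the reversed process.

The function $g_r$ has spectrum in $|k|\le4/r$, and $g_r^2\lesssim r^{-3}\omega_r$. Write $1-P_{r/16}=\sum_{r'\le r/32}\Delta_{r'}$. Multiplication by $g_r$ shifts frequencies by at most $1/(8r')$. So in the term with $\Delta_{r'}$ we may replace $v$ by $\widetilde\Delta_{r'}v$. Also $\int\omega_r|P_{r/16}f|^2\lesssim\int\omega_rf^2$, by the decay of the kernel. Almost orthogonality in $r'$ and the Cauchy--Schwarz inequality in $r$ now give
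\begin{align*}
\Big\|\sum_r\mathcal T_r[g_r]\Big\|^2&\lesssim\sum_{r'}(r')^{3/2}\sum_{r\ge32r'}\Big(\frac r{r'}\Big)^{1/4}r^{-3}\int\omega_r|\widetilde\Delta_{r'}v|^2\\
&=\sum_{r'}(r')^{-3/2}\int b_{r'}|\widetilde\Delta_{r'}v|^2,\qquad\text{where } b_{r'}=\sum_{r\ge32r'}\Big(\frac{r'}r\Big)^{11/4}\omega_r .
\end{align*}
Let $V$ be the time integral of the last expression. The brackets of $\mathcal M$ and $\hat{\mathcal M}$ are at most $CV$. For $x\in J$ we have $g_x^2\lesssim r^{-3}\la\operatorname{dist}(\cdot,J)/r\ra^{-2}$, so the same computation, box by box, bounds the last term of \eqref{third} by $CV$. Finally,
\[
b_{r'}\lesssim1,\qquad\sum_{r'}(r')^{-5/2}\iint b_{r'}\lesssim\sum_rr^{-5/2}\iint\omega_r\lesssim|\mathcal B| .
\]
Lemma \ref{lemexp} gives $\E e^{cV}\le e^{C|\mathcal B|}$. We conclude with H\"older's inequality and the bound $\E e^{c\mathcal M}\le(\E e^{2c^2\la\mathcal M\ra})^{1/2}$, applied to both martingales.
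\end{proof}

\subsection{Proof of Proposition \ref{propY}}

\subsubsection{The event $\Omega_\e$}
Each $v(z)$ is Gaussian with variance at most $C/\e$. On a grid whose mesh is a power of $\e$, we therefore have $|v|\le\frac12\nu\e^{-1/2}$ outside an event of probability $\e^{-C}e^{-c\nu^2}$. Stationarity and the equation give
\[
\|v(z)-v(z')\|_{L^q(\PP)}\le C_q\e^{-C}|z-z'|^{3/4},
\]
with $C$ independent of $q$. Kolmogorov's criterion then controls $v$ between the grid points, if the mesh is a large enough power of $\e$. This proves the bound on $\PP(\Omega_\e^c)$.

\subsubsection{Counting the bad scales}
Define the weight
\[
w_R(r,z)=\Big(\frac{\max(r,R,|z|)}{\min(r,R)}\Big)^{1/8}\ge1 .
\]
It varies slowly, in the sense that
\begin{equation}\label{temp}
w_R(r',z')\lesssim w_R(r,z)\Big(\frac{\max(r,r',|z-z'|)}{\min(r,r')}\Big)^{1/8}.
\end{equation}
For a box $B$ let $w_R(B)$ be its value at a corner of $B$, and set
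\[
\G(R)=1\vee\max_B\frac{G_B}{w_R(B)} .
\]
For each $R$, at most $Cn^3$ boxes satisfy $w_R(B)^8\le n$. Put $w(B)=\min_{R\in\mathcal R}w_R(B)$ and $\Sigma=\sum_B(G_B-w(B))^+$. By Lemma \ref{lempeierls},
\[
\E e^{c\Sigma}\le\sum_{\mathcal B}\E\exp\Big(c\sum_{B\in\mathcal B}(G_B-w(B))\Big)\le\prod_B\big(1+e^{C-cw(B)}\big)\le e^{Cm}.
\]
If $\G(R)>M\ge2$, some box satisfies $G_B>Mw_R(B)$. This box contributes at least $G_B/2$ to $\Sigma$. Since $w_R(B)^8\ge\max(r/R,R/r)$, the same box can serve at most $1+16\log_2(G_B/M)\lesssim G_B/M$ scales $R$. So the number of scales in (1) is at most $C\Sigma/M$, and (1) follows from Markov's inequality.

\subsubsection{The slopes}
The rest of the proof is deterministic and takes place on $\Omega_\e$, where $\Phi(v)=v^2$. Fix $R\ge\e^{9/10}$, and abbreviate $\G=\G(R)$ and $w=w_R(r,x,t)$. Let
\[
S=\sup_{r,x,t}\ \frac{\sqrt r\,|\Delta_rv_t(x)|}{w},
\]
the supremum being over all scales. It is finite on $\Omega_\e$. We claim that
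\begin{equation}\label{slope}
S\lesssim\G .
\end{equation}
For $r<r_*$ we have $\sqrt r|\Delta_rv|\lesssim\nu^2\le w$, because $w\ge(\e^{9/10}/r_*)^{1/8}$. So let $r\ge r_*$, and let $s,t$ lie in one time interval $I$ at scale $r$.

Let $\mathcal K$ be any of the operators $P_r$, $\Delta_r$, $r\partial_x\Delta_r$, possibly composed with one or two convolutions by $\rho_\e$. Then $\mathcal K=\mathcal KP_{r/2}$, and the kernels of $\mathcal K$ and $P_{r/2}$ are $O(r^{-1}\la x/r\ra^{-10})$. Together with \eqref{temp}, this turns the averages in $G_B$ into pointwise bounds:
\begin{equation}\label{point}
\int_I|\Delta_rv(x)|^2\,d\tau\lesssim\sqrt r\,\G w,\quad|\Delta_r(N_t-N_s)(x)|\lesssim\frac{\G w}{\sqrt r},\quad\Big|\int_s^t\mathcal KH_r(x)\,d\tau\Big|\lesssim\sqrt r\,\G w .
\end{equation}
Summing the blocks at scales $r'\ge r/16$ and using \eqref{temp}, we get $|P_{r/16}v|\lesssim Sr^{-1/2}w$. Since $v^2-c_\e=H_r+{:}(P_{r/16}v)^2{:}$, it follows that
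\begin{equation}\label{current}
\Big|\int_s^t\mathcal K(v^2-c_\e)(x)\,d\tau\Big|\lesssim\sqrt r\Big[\G w+\frac{|t-s|}{r^{3/2}}(1+S)^2w^2\Big].
\end{equation}

Now let $y(t)=\sqrt r\,\Delta_rv_t(x)$. The field $v$ satisfies
\[
dv=-\Le v\,dt+\lambda\partial_x\rho_\e*\rho_\e*(v^2-c_\e)\,dt+dN,
\]
and Lemma \ref{lemkernel} gives $\sqrt r\,|\Le\Delta_rv|\lesssim r^{-3/2}Sw$. By \eqref{point} and \eqref{current}, if $|t-s|\le\sigma r^{3/2}$ then
\[
|y(t)-y(s)|\lesssim\G w+\sigma(1+S)^2w^2 .
\]
For $\sigma\le1/4$, the first bound in \eqref{point} provides such an $s\in I$ with $y(s)^2\lesssim\G w/\sigma$. Choosing $\sigma=\delta/((1+S)w)$ with $\delta\le1/4$, we obtain
\[
\frac{|y(t)|}w\lesssim\G+\delta(1+S)+\Big(\frac{\G(1+S)}\delta\Big)^{1/2}.
\]
Take the supremum and choose $\delta$ small. The terms containing $S$ can then be absorbed, which proves \eqref{slope}.

\subsubsection{The remainder}
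By \eqref{slope}, the right side of \eqref{current} is $O(\sqrt r\,\G^2w^2)$. To estimate $\Delta_rY_t$ for $r\ge r_*$, cut $[0,t]$ along the time intervals at scale $r$. On each piece $[a,b]$ use the identity
\[
\int_a^be^{-(t-s)\Le}F_s\,ds=e^{-(t-a)\Le}\int_a^bF_\tau\,d\tau+\int_a^b\Le e^{-(t-s)\Le}\Big(\int_s^bF_\tau\,d\tau\Big)ds
\]
with $F=\Delta_r\rho_\e*(v^2-c_\e)=\widetilde\Delta_rF$. By Lemma \ref{lemkernel} and \eqref{temp}, the contributions of the pieces decay exponentially with their distance from $t$. Hence
\begin{equation}\label{block}
|\Delta_rY_t(x)|\lesssim\sqrt r\,\G(R)^2\,w_R(r,x,t)^2 .
\end{equation}
If $t\le r^{3/2}$ there are at most three pieces, and the same argument gives \eqref{block} for $P_rY_t$.

For the smallest scales we use $|v^2-c_\e|\lesssim\nu^2/\e$ and Lemma \ref{lemkernel}:
\[
\sum_{r<r_*}\|\Delta_rY\|_\infty\lesssim r_*^{3/2}\nu^2/\e=\nu^5\e^{1/2}\le\sqrt R .
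\]
On $Q(R)$ and for $r\le R$ we have $w_R^2=(R/r)^{1/4}$. Summing \eqref{block} in the decomposition $Y=P_RY+\sum_{r<R}\Delta_rY$ gives (2). With reference scale $1$ we have $w_1^2=r^{-1/4}$ everywhere, and the same sum gives (3). \qed

\subsection{Proof of Proposition \ref{propp}}
The bound is trivial for $r>t^{2/3}$. By monotonicity in $r$, we may assume that $r$ is a scale. Define $m$ by $2^m\le t^{2/3}/r<2^{m+1}$. We shall prove
\begin{equation}\label{goal}
\PP\Big(\sup_xp^0_{x,t}([-r,r])>C2^{-2m/3}\Big)\lesssim2^{-100m}.
\end{equation}
By translation invariance and a union bound, the expectation in the proposition is then at most
\[
C2^{-2m/3}+\min(1,Cr^{-1}2^{-100m})\lesssim r^{-1/100}(r/t^{2/3})^{2/3}\le r^{3/5}t^{-1/2}.
\]

We choose a large power of two $K$, then a large $M$, and finally $\lambda_0$. Until $K$ is fixed, constants without a subscript do not depend on $K$.

\subsubsection{The barriers}
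Call a scale $R$ \emph{admissible} if $r\le R$ and $8K^7R\le2^mr$. Divide the admissible scales into $20\log_2K$ classes, so that consecutive scales in a class have ratio $K^{20}$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[\frac1{4K^2},2]$ and supported in $[\frac1{8K^2},4]$. To each class associate
\begin{equation}\label{Psi}
\Psi(x)=\sum_{R\text{ in the class}}\sqrt R\,\chi(|x|/R).
\end{equation}
The terms have disjoint supports, so $\|\Psi'\|^2\le C_Km$.

An admissible $R$ is \emph{good} if $\G(K^7R)\le M$ and $\G^\Psi(K^7R)\le M$, where $\Psi$ belongs to the class of $R$. We work on the intersection of $\Omega_\e$ with the events $\Omega_\e^\Psi$ of all classes.

Let $R$ be good, and let $d$ be the difference \eqref{diff} for its class. By \eqref{maxp}, $d\ge0$ everywhere. By Proposition \ref{propY}(2),
\[
|d-e^{-t\Le}\Psi|\lesssim\lambda M^2K^{7/2}\sqrt R\qquad\text{on }Q(K^7R).
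\]
So if $\lambda_0$ is small in terms of $K$ and $M$, Lemma \ref{lembarrier} gives
\begin{equation}\label{bar}
d\ge c\sqrt R\ \text{ on }Q(R)\setminus Q(K^{-2}R),\qquad d\le CK^{-5}\sqrt R\ \text{ on }Q(K^7R)\setminus Q(K^5R).
\end{equation}

\subsubsection{One step}
Let $\zeta_R$ be the point at which the path $(X_s,s)$ first enters $Q(R)$. Events involving $\zeta_R$ are understood to require that the path enters $Q(R)$. For $r_1\le r_2/2$, $r_2>2\e$ and $|z|>r_2$, we have
\begin{equation}\label{jump}
\mathbf P_z\big(\zeta_{r_2}\in Q(r_1)\big)\lesssim(r_1/r_2)^{5/2}.
\end{equation}
Indeed, this event requires a jump from $\{|x|\ge r_2\}$ into $[-r_1,r_1]$ at a time in $[0,r_1^{3/2}]$. Such a jump is longer than $\e$. By \eqref{gen} its rate is $O(r_1r_2^{-5/2})$, whatever the environment.

For good $R$ and $|z|>K^5R$ we claim that
\begin{equation}\label{shell}
\mathbf P_z\big(|\zeta_R|>K^{-2}R\big)\lesssim K^{-5}.
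\end{equation}
If $|z|\le K^7R$, this follows from \eqref{super}, \eqref{bar} and $d\ge0$. Otherwise, stop the path when it first enters $Q(K^7R)$. By \eqref{jump} it lands in $Q(K^5R)$ with probability $O(K^{-5})$. If it lands elsewhere, the first case applies.

Define the nonincreasing function
\[
\pi(R)=\sup_{|z|>R}\mathbf P_z(|X_0|\le r).
\]
A path ending in $[-r,r]$ must enter $Q(R)$ for every $R\ge r$. Apply the strong Markov property at $\zeta_R$. Use \eqref{shell} if $|\zeta_R|>K^{-2}R$, and use \eqref{jump} if $2^{-i-1}K^{-2}R<|\zeta_R|\le2^{-i}K^{-2}R$ for some $i\ge0$. For good $R$ this yields
\begin{equation}\label{rec}
\pi(K^5R)\le CK^{-5}\sum_{i\ge0}2^{-5i/2}\,\pi(2^{-i-1}K^{-2}R).
\end{equation}

\subsubsection{The iteration}
Let $b(R)$ be the number of scales $R'\in(r,R]$ for which $K^{-5}R'$ is not a good admissible scale. We show by induction on the scale $R$ that
\begin{equation}\label{ind}
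\pi(R)\le(r/R)^{7/10}\,2^{b(R)}.
\end{equation}
For $R\le r$ this is trivial. If $K^{-5}R$ is not good, it follows from $\pi(R)\le\pi(R/2)$. If $K^{-5}R$ is good, \eqref{rec} bounds $\pi(R)$ by the right side of \eqref{ind} multiplied by
\[
CK^{-5}\sum_{i\ge0}2^{-5i/2}(2^{i+1}K^7)^{7/10}\le C'K^{-1/10}.
\]
We fix $K$ so that this factor is at most $1$.

Suppose that at most $m/30$ admissible scales are not good. Then $b(2^{m-1}r)\le m/30+C_K$, and \eqref{ind} gives
\[
\sup_xp^0_{x,t}([-r,r])\le\pi(2^{m-1}r)\le C_K2^{-2m/3}.
\]
If more than $m/30$ admissible scales are not good, then one of the $1+20\log_2K$ solutions involved has $\G>M$ at more than $c_Km$ scales. By Proposition \ref{propY}(1) and \eqref{CM}, this has probability at most $C_Ke^{C_Km-c_K'Mm}$. We fix $M$ so that this is $O(2^{-100m})$.

Finally, \eqref{CM} shows that one of the events $\Omega_\e$, $\Omega_\e^\Psi$ fails with probability at most $C_{K,q}e^{C_Km}\e^{q/2}$. Since $2^m\le1/\e$, this is also $O(2^{-100m})$ for large $q$. This proves \eqref{goal}. \qed

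\section{Characterization of the limit points}\label{secchar}

\subsection{Limit points are energy solutions}
Let $h$ be a limit given by Proposition \ref{propcomp}, and let $u=\partial_xh$. Then $u=\mathcal S(u_0,W)$ for a measurable map $\mathcal S$, and $u$ is adapted to the filtration of $(u_0,W)$.

Condition (1) of Definition \ref{defes} is inherited from $u^\e$. Condition (2) follows from \eqref{ito} and Fatou's lemma. For (3), note that on $\Omega_\e$
\[
u^\e_t(\varphi)=u_0(\varphi)-\int_0^tu^\e_s(\Le\varphi)\,ds-\lambda\int_0^t\la v_s^2,\rho_\e*\varphi'\ra\,ds+W_t(\sqrt{2\Le}\,\varphi).
\]
By \eqref{ito}, replacing $v$ by $\rho_\delta*u^\e$ costs $O(\delta^{1/4})$ in $L^2(\PP)$. Letting $\e\to0$ and then $\delta\to0$ gives \eqref{weak}.

The reversal of $u^\e$ has the law of the stationary solution with coupling $-\lambda$, which is the law of $-u^\e$. So the reversal of $u$ has the law of $-u$, and (4) follows. Thus $u$ is a stationary energy solution with noise $W$.

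The argument for (3), applied to the spatial mean of $h^\e$, also gives
\begin{equation}\label{zero}
\la h_t,1\ra=\lambda\lim_{\delta\to0}\int_0^t\la{:}(\rho_\delta*u_s)^2{:},1\ra\,ds .
\end{equation}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
Let $\tilde u$ be any stationary energy solution, with noise $\tilde W$. By Proposition \ref{propgpp}, $\tilde u$ has the law of $u$. By \eqref{weak}, the pair $(\tilde u,\tilde W)$ then has the law of $(u,W)$. Hence $\tilde u=\mathcal S(\tilde u_0,\tilde W)$ almost surely. In particular, by \eqref{zero}, all limit points in Proposition \ref{propcomp} coincide. So the stationary solutions $h^\e$ converge in probability as $\e\to0$.

For $f\in C(\T)$ put
\[
\Theta_{\e,\e'}(f)=\E\big[1\wedge\|h^\e[f]-h^{\e'}[f]\|_\infty\big].
\]
By \eqref{maxp}, this function of $f$ is $2$-Lipschitz and is unchanged when a constant is added to $f$. We have just shown that its integral against the law of $\partial_x^{-1}u_0$ tends to zero as $\e,\e'\to0$. That law charges every ball in the space of continuous functions of mean zero. Therefore $\Theta_{\e,\e'}(f)\to0$ for every $f$, and $h^\e[f]$ converges in probability to an adapted limit $h[f]$.

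The bounds \eqref{maxp} pass to the limit for $f,g$ in a countable dense set, and then define the required version by continuity. This proves Theorem \ref{thm1}. By Fubini's theorem, $\mathcal S$ is given by \eqref{formula}. This proves strong existence and pathwise uniqueness, and Malliavin differentiability is part of Proposition \ref{propcomp}.

Finally, suppose that $\lambda\ne0$ and that $u$ is Gaussian. Take a smooth nonzero $\psi\in L^2_0$, multiply \eqref{weak} by $F=u_0(\psi)^2-\|\psi\|^2$, and take expectations. The terms linear in $u$ and the martingale term vanish, so $\E[F\mathcal A_{0,t}(\varphi)]=0$. On the other hand, Wick's formula gives
\[
\E[F\mathcal A_{0,t}(\varphi)]=-2\int_0^t\la\psi_s^2,\varphi'\ra\,ds,\qquad\psi_s=\E[u_0(\psi)\,u_s].
\]
We have $\|\psi_s\|\le\|\psi\|$ and $\psi_s\to\psi$ weakly as $s\to0$, so the convergence is strong. Dividing by $t$ and letting $t\to0$, we get $\la\psi^2,\varphi'\ra=0$ for all $\varphi$. Then $\psi^2$ is constant, which is impossible for such a $\psi$. \qed

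\appendix

\section{Properties of the fractional heat kernel}\label{appA}

The kernel of $e^{-t\Le}$ is the law on $\T$ of $L_t+L'_t$. Here $L$ is a symmetric $3/2$-stable process, and $L'$ is an independent symmetric compound Poisson process with $\E|L_t'|^2\le tr_*^{1/2}$. For a convolution operator with kernel $\kappa$, let
\[
\|\kappa\|_r=\int\la y/r\ra\,|\kappa|(dy).
\]
This norm is submultiplicative.

\begin{lem}\label{lemkernel}
For scales $r\ge r_*$ and $t\ge0$,
\begin{gather*}
\|e^{-t\Le}\|_r\lesssim\la t/r^{3/2}\ra,\qquad\|\Le P_{r/8}\|_r\lesssim r^{-3/2},\\
\|e^{-t\Le}\widetilde\Delta_r\|_r+r^{3/2}\|\Le e^{-t\Le}\widetilde\Delta_r\|_r\lesssim e^{-ct/r^{3/2}}.
\end{gather*}
For every scale $r$, the norm of $e^{-t\Le}\Delta_r$ on $L^\infty$ is $O(e^{-ct/r^{3/2}})$.
\end{lem}

\begin{proof}
The first bound follows from $\E|L_t|\lesssim t^{2/3}$ and the variance of $L'$. The kernel of $\Lambda P_{r/8}$ is $O(r^{-5/2}\la y/r\ra^{-5/2})$. By Taylor's formula, that of $\mathcal JP_{r/8}$ is $O(r_*^{1/2}r^{-3}\la y/r\ra^{-10})$. This gives the second bound.

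After rescaling by $r$, the symbol of $e^{-t\Lambda}\widetilde\Delta_r$ is smooth and supported in a fixed annulus, and each of its derivatives is $O(e^{-ct/r^{3/2}})$. Hence $\|e^{-t\Lambda}\widetilde\Delta_r\|_r\lesssim e^{-ct/r^{3/2}}$ for every scale. The remaining claims follow by composing with $e^{-t\mathcal J}$ and $\Le P_{r/8}$. The operator $e^{-t\mathcal J}$ is a contraction of $L^\infty$ and satisfies the first bound.
\end{proof}

\begin{lem}\label{lembarrier}
Let $\Psi$ be given by \eqref{Psi}, and let $R$ belong to its class. If $K$ is large and $\e$ is small in terms of $K$, then $D(x,t)=e^{-t\Le}\Psi(x)$ satisfies
\[
D\ge c\sqrt R\ \text{ on }Q(R)\setminus Q(K^{-2}R),\qquad D\le CK^{-5}\sqrt R\ \text{ on }Q(K^7R)\setminus Q(K^5R),
\]
with $c$ and $C$ independent of $K$.
\end{lem}

\begin{proof}
We have $D(z)=\E\Psi(x+L_t+L'_t)$. In both regions $|z|\ge K^{-2}\e^{9/10}$. Hence $\PP(|L'_t|>|z|/4)\le16(r_*/|z|)^{1/2}$, which tends to zero uniformly as $\e\to0$.

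By scaling and compactness, the probability that $|z|/2<|x+L_t|<3|z|/2$ is bounded below by an absolute constant. If this happens and $|L_t'|\le|z|/4$, then for $z$ in the first region $\Psi(x+L_t+L_t')\ge\sqrt R$. This proves the lower bound.

Now let $z$ be in the second region. The density of $L_t$ at $y\in\T$ is $O(1/\max(|y|,t^{2/3}))$. So the term of $\Psi$ at scale $R$ contributes at most $\sqrt R\,(CR/|z|+o(1))\lesssim K^{-5}\sqrt R$. The smaller scales contribute at most $K^{-10}\sqrt R$. To reach the support of the term at a scale $R'\ge K^{20}R$ requires a displacement of at least $R'/(16K^2)$. This has probability $O(t(K^2/R')^{3/2})$. Since $t\le(K^7R)^{3/2}$, that term contributes $O(K^{27/2}\sqrt R\,R/R')$. The sum over $R'$ is $O(K^{-13/2}\sqrt R)$.
\end{proof}

\section{A pathwise martingale inequality}\label{appB}

The following inequality is in the spirit of \cite{BS}.

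\begin{lem}\label{lemrange}
Let $\mathcal M$ be a continuous martingale on an interval $I$. There is a predictable process $\vartheta$ with $|\vartheta|\le1$ such that
\[
\sup_{s,t\in I}|\mathcal M_t-\mathcal M_s|\le2+\int_I\vartheta\,d\mathcal M+\int_Id\la\mathcal M\ra .
\]
\end{lem}

\begin{proof}
Assume that $I=[0,T]$ and $\mathcal M_0=0$. Let $\mathcal M^*$ be the running maximum, let $y=\mathcal M^*-\mathcal M$, and let $f(y)=\sqrt{1+y^2}$. The process $\mathcal M^*$ increases only when $y=0$, and $f'(0)=0$. Since $f''\le1$, It\^o's formula gives
\[
y_T\le f(y_T)\le1-\int_If'(y)\,d\mathcal M+\tfrac12\la\mathcal M\ra_T .
\]
Hence $\mathcal M^*_T\le1+\int_I(1-f'(y))\,d\mathcal M+\frac12\la\mathcal M\ra_T$, with an integrand in $[0,1]$. Adding the same inequality for $-\mathcal M$ proves the lemma.
\end{proof}

\end{document}
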